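\documentclass{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\Af}{\mathbf{A}_{\mathrm f}}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\W}{\mathbf{W}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\mE}{\mathcal{E}}
\newcommand{\mH}{\mathcal{H}}
\newcommand{\mJ}{\mathcal{J}}
\newcommand{\mK}{\mathcal{K}}
\newcommand{\mP}{\mathcal{P}}
\newcommand{\mS}{\mathcal{S}}
\newcommand{\mV}{\mathcal{V}}
\newcommand{\mW}{\mathcal{W}}
\newcommand{\bn}{\mathbf{n}}
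\newcommand{\bu}{\mathbf{u}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\mm}{\mathbf{m}}
\newcommand{\sw}{\mathsf{w}}
\newcommand{\Nm}{\mathrm{N}}
\newcommand{\ov}{\overline}
\newcommand{\db}{\bar\partial}
\newcommand{\Zl}{\overline{\mathbf Z}_\ell}
\newcommand{\Lint}{L^{\mathrm{int}}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GSO}{GSO}
\DeclareMathOperator{\U}{U}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\length}{length}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Harder's conjecture for $\U(2,2)$ and the symmetric square]{The unitary analogue of Harder's conjecture and the Bloch--Kato conjecture for the symmetric square of a modular form}
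\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11F33 (primary), 11F55, 11F67, 11F80 (secondary)}

\begin{abstract}
Let $K$ be an imaginary quadratic field and $\phi$ a newform of weight $k\geq4$, arbitrary level and character $\chi_K^k$. Let $\ell>2k$ be a good prime at which the residual representation of $\phi$ is absolutely irreducible over $K$. We show that divisibility of a critical value $L(\Sym^2\phi,m)$, $m>k$, by a prime above $\ell$ forces a congruence between cusp forms on $\U(2,2)$ and a representation induced from the Siegel parabolic. For such $\ell$, and Hecke operators away from $\ell$, this proves Dummigan's unitary analogue of Harder's conjecture. We deduce the lower bound predicted by Bloch and Kato for the Selmer group over $\Q$ at each of these critical points. We assume neither ordinarity nor the non-vanishing of auxiliary $L$-values modulo $\ell$.
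\end{abstract}

\maketitle

\section{Introduction}

According to Bloch and Kato \cite{BK}, a critical $L$-value divided by the right period measures the order of a Selmer group. For the symmetric square of a newform $\phi$ of weight $k$, the critical integers to the right of the center are the even $m$ with $k\leq m\leq 2k-2$. The point $m=k$ is governed by deformation theory and was treated by Diamond, Flach and Guo \cite{DFG}. At the other points upper bounds for Selmer groups come from Euler systems (see \cite{LZ}), and lower bounds from congruences. Klingen Eisenstein series on $\mathrm{GSp}_4$ were used for this purpose by Urban \cite{Urban} in ordinary families, and by Dummigan \cite{Dum01} in level one.

Klosin \cite{Kl09,Kl15} worked instead on the group $\U(2,2)$ of an imaginary quadratic field $K$. For forms of character $\chi_K$ he produced congruences between Maass lifts and other hermitian modular forms, and from them a lower bound at the single point $m=k+1$. His bound concerns the Selmer group over $K$ rather than over $\Q$. It also requires that $\phi$ be ordinary and that a product of two auxiliary $L$-values be a unit.

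For $m>k+1$ there is no Maass lift. Dummigan \cite{Dum} conjectured that a large prime dividing the $L$-value should nevertheless give a congruence between a cuspidal representation of $\U(2,2)$ and a representation induced from the base change of $\phi$ along the Siegel parabolic; see \cite[\S8.4]{Kl15}. This is the unitary analogue of Harder's conjecture \cite{Harder}. Numerical support was found in \cite{DS}, and Berger \cite{Berger} showed that such congruences yield Selmer classes of the expected sign. Harder's original conjecture has been attacked through holomorphic Klingen Eisenstein series, under auxiliary hypotheses on the prime \cite{ACIKY,KT}; for Klingen congruences on unitary groups see also \cite{Takeda}. The Eisenstein series in Dummigan's conjecture is not holomorphic.

In this paper we prove that conjecture, and the corresponding Bloch--Kato inequality, in the following generality. Let $\phi\in S_k(N,\chi_K^k)$ be a newform with $k\geq4$. For even $k$ this is any newform on $\Gamma_0(N)$, and $K$ is auxiliary. Let $\ell>2k$ be prime to $N$ and unramified in $K$, and suppose that $\ov\rho_\phi|_{G_K}$ is absolutely irreducible. We bound the index of the Eisenstein ideal from below by the $L$-value (Theorem \ref{main}), which gives Dummigan's congruence (Corollary \ref{harder}). We then prove (Theorem \ref{selmer}) that for \emph{every} even $m$ with $k<m\leq2k-2$,
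\begin{equation}\label{intro}
\length_{\Oo}H^1_\Sigma\bigl(\Q,\Sym^2\rho_\phi(1-m)\otimes E/\Oo\bigr)\ \geq\ \val_\varpi\Lint_\Sigma(\Sym^2\phi,m).
\end{equation}
Here $\Sigma$ is the set of primes dividing $N$, at which both the local conditions and the Euler factors are omitted. The case $m=k+1$ gives the inclusion over $\Q$ left open in \cite[\S9]{Kl15}.

We do not prove the opposite inequality. Our congruences do not involve the Hecke operators at $\ell$, and we do not control the level of the cusp forms at the bad primes. The congruences are independent of the endoscopic classification \cite{Mok}, but \eqref{intro} uses it.

We follow Harder's principle that congruences come from denominators of Eisenstein classes, and apply it to coherent cohomology in degree one. The Eisenstein series gives a $\db$-closed $(0,1)$-form $\mE$. We construct a second closed form $\Xi$ with the same leading constant term, by multiplying a theta lift of $\phi$ by a holomorphic hermitian theta series. The difference $\Xi-\mE$ is square-integrable, and its harmonic part is cuspidal. We then evaluate a Fourier--Jacobi period $\mP$ on both forms. With $\Omega$ the product of the two periods of $\phi$, we find
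\[
\frac{\mP(T\Xi)}{\Omega}\in\Zl\quad\text{for all Hecke operators }T,\qquad
\frac{\mP(\mE)}{\Omega}=\frac{\text{four twisted $L$-values of }\phi}{\Lint_\Sigma(\Sym^2\phi,m)\cdot\text{a Dirichlet $L$-value}}.
\]
The twisting character can be chosen so that the numerator is a unit, and the congruence follows. Since $\Xi$ is explicit, we need no integral models and no control of torsion in cohomology.

Several ingredients have earlier sources. The theta kernel is of the kind introduced by Kudla and Millson \cite{KM} (with coefficients, \cite{FM}), and we find its Fourier--Jacobi coefficients by the method of \cite{Kudla}. The period $\mP$ is a cohomological form of a Rankin--Selberg integral from \cite{GRS}. The non-vanishing result uses Washington's trace argument \cite{Wash} and a device of Morgan, Rapinchuk and Sury \cite{MRS}. The underlying fact, that modular symbols with prime power denominator generate homology, is proved in \cite[Theorem 4.9]{Cusp}; we include a proof of the variant that we need.

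Section \ref{notation} fixes notation and Section \ref{nonvan} contains the non-vanishing result. The period is defined in Section \ref{forms} and the lift in Section \ref{lift}. The two periods are computed in Section \ref{eis}. Sections \ref{cong} and \ref{bk} contain the main theorems.

\section{Notation and terminology}\label{notation}

\subsection{Number fields and measures}
Let $K\subset\C$ have discriminant $-D$ and character $\chi_K$, and put $\Nm x=x\ov x$. Write $e(x)=e^{2\pi ix}$, and let $\psi$ be the character of $\A/\Q$ with $\psi_\infty=e$. We fix a prime $\ell$ and an isomorphism $\C\cong\ov\Q_\ell$. A number is \emph{integral} if it lies in $\Zl$, and $a\doteq b$ means $a\in b\,\Zl^\times$. Let $E/\Q_\ell$ be a sufficiently large finite extension, with valuation ring $\Oo$ and uniformizer $\varpi$. The cyclotomic character is $\epsilon$, and it has Hodge--Tate weight $1$.

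A Schwartz function on a finite adelic space is \emph{admissible} if its $\ell$-component is the characteristic function of the standard lattice and its values are cyclotomic numbers with denominator prime to $\ell$. Complex conjugation and Weil representations away from $\ell$ preserve admissibility. At good primes, standard lattices and maximal compact subgroups have volume $1$. At a bad prime $p$, open pro-$p$ subgroups have volume a power of $\sqrt p$, which is a unit.

\subsection{Modular forms}\label{mf}
Let $\phi=\sum a_ie(i\sigma)\in S_k(N,\chi_K^k)$ be a newform with $k\geq4$. Let $\rho_\phi:G_\Q\to\GL_2(\Oo)$ be its Galois representation, of determinant $\chi_K^k\epsilon^{k-1}$. We assume throughout that
\begin{equation}\label{hyp}
\ell>2k,\qquad \ell\nmid ND,\qquad \ov\rho_\phi|_{G_K}\text{ is absolutely irreducible.}
\end{equation}
The unitary base change $\pi_K$ of $\phi$ to $K$ is then cuspidal, with trivial central character. Fix an even $m$ with $k<m\leq2k-2$ and put
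\[
n=k-2,\qquad w=m-k+1,\qquad j=k-w,\qquad s_0=\tfrac{w-1}2,\qquad s_1=\tfrac{j-1}2 .
\]
Thus $2\leq w\leq k-1$ and $j$ is odd.

Let $\Sigma$ be a finite set of primes containing the divisors of $ND$ but not $\ell$, and put $S=\Sigma\cup\{3\}$. \emph{If $w=2$ we require that $\Sigma$ contain an inert prime $r\nmid N$ for which $a_r(r-1)$ is a unit.} Such primes exist. Otherwise $(1-\chi_K)(1-\ov\epsilon)\tr\ov\rho_\phi=0$, so $\ov\rho_\phi$ would be isomorphic to its twist by $\chi_K$ or by $\ov\epsilon$, contrary to \eqref{hyp}.

The modular symbol $\{a,b\}\mapsto\bigl(P\mapsto\int_a^b\phi P\,dz\bigr)$, where $\deg P\leq n$, can be written as $\Omega^+\Psi^++\Omega^-\Psi^-$. Here $\Psi^\pm$ are eigensymbols for $z\mapsto-z$, integral on $\Oo[z]$ and non-zero modulo $\varpi$. The $\Omega^\pm$ are the canonical periods \cite{Vatsal}. Put $\Omega=\Omega^+\Omega^-$ and
\[
\Lint_\Sigma(\Sym^2\phi,m)=\frac{L^\Sigma(\Sym^2\phi,m)}{\pi^{m+w}\,\Omega},\qquad
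\Lint_\Sigma(\chi_K^w,w)=\frac{L^\Sigma(\chi_K^w,w)}{\pi^w},
\]
where $L^\Sigma$ omits the Euler factors at $\Sigma$. The first number is algebraic \cite{Sturm} and the second is integral.

\begin{fact}\label{pet}
Let $\Gamma\subset\Gamma_1(N)$ be a congruence subgroup of level prime to $\ell$, and let $F\in M_k(\Gamma)$ have integral Fourier coefficients. Then the Petersson product $\langle F,\phi\rangle_\Gamma$, not divided by the volume, lies in $\Omega\Zl$.
\end{fact}

Indeed, taking a trace reduces us to $\Gamma=\Gamma_1(N)$. Then $\eta_\phi\langle F,\phi\rangle/\langle\phi,\phi\rangle$ is integral, where $\eta_\phi$ is the congruence number. Hida's formula \cite{Hida} gives $\langle\phi,\phi\rangle\doteq\eta_\phi\Omega$, because under \eqref{hyp} the localized cohomology is free over the Hecke algebra \cite[Theorem 2.1]{FJ}. The next fact is visible from the Fourier expansion.

\begin{fact}\label{hecke}
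Let $1\leq l<\ell-1$, $l\neq2$, and let $\varphi$ be admissible on $\Af^2$. The holomorphic Eisenstein series $(l-1)!\,(2\pi i)^{-l}\sum'\varphi(c,d)(c\sigma+d)^{-l}$ (with Hecke summation if $l=1$) has integral Fourier coefficients at all cusps.
\end{fact}

\subsection{The unitary group}
Let $U=\U(2,2)$, with Siegel parabolic $P$, Levi elements $\mm(a)$ for $a\in\GL_2(K)$, and unipotent elements $\bn(X)$. Here $X$ lies in the space $V_1$ of hermitian $2\times2$ matrices. We write $\left[\begin{smallmatrix}b&x\\ \ov x&a\end{smallmatrix}\right]=ae_2+x+be_2'$. On $V=\Q e_1\oplus V_1\oplus\Q e_1'$ put
\[
q(a_1e_1+a_2e_2+x+b_2e_2'+b_1e_1')=\Nm x-a_1b_1-a_2b_2,
\]
and $(x,y)=q(x+y)-q(x)-q(y)$. The signature is $(4,2)$.

Let $\tilde U=\{(g,\alpha)\in U\times K^\times:\det g=\ov\alpha/\alpha\}$, an extension of $U$ by $\mathbf G_m$. The exceptional homomorphism $\tilde U\to\GSO(V)$ sends $(g,\alpha)$ to $\alpha\wedge^2g$. We lift $\mathrm{SU}(2,2)$ to $\tilde U$ with $\alpha=1$, and $\mm(a)$ with $\alpha=\ov{\det a}$. Then $P$ is the stabilizer of the line $\Q e_1$. The element $\mm(a)$ fixes $e_1'$ and acts on $V_1$ by $X\mapsto aXa^*$. The element $\bn(X)$ sends $y\in V_1$ to $y+(X,y)e_1$, and $e_1'$ to $e_1'+X+q(X)e_1$. Put
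\[
\bt(\alpha)=\mm\left[\begin{smallmatrix}\alpha&\\&1\end{smallmatrix}\right],\qquad
\bu(x)=\mm\left[\begin{smallmatrix}1&\\ \ov x&1\end{smallmatrix}\right],\qquad
\bu'(x)=\mm\left[\begin{smallmatrix}1&x\\&1\end{smallmatrix}\right].
\]

Points of the hermitian half-space $\HH\subset V_1\otimes\C$ are written $Z=\tau'e_2+z+\tau e_2'$ with $z\in K\otimes\C$. We extend $\Nm$ to a quadratic form on $K\otimes\C$. There are unique $x_1,x_2\in K\otimes\R$, $c\in\R$ and $t>0$ with
\begin{equation}\label{coord}
Z=\bn(ce_2+x_2)\bu(x_1)(ite_2+\tau e_2').
\end{equation}
So $z=x_2+\tau x_1$ and $\tau'=c+it+\tau\Nm x_1$. With $v=\im\tau$ we have $\det\im Z=tv$. Let $\HH_t$ be the hypersurface on which $t$ is constant.

The Klingen parabolic $Q$ is the stabilizer of $\langle e_1,e_2\rangle$. Its unipotent radical $N_Q$ consists of the $\bn(ce_2+x_2)\bu(x_1)$. The Jacobi group is $\mJ=N_Q\rtimes\U(1,1)$, where $\U(1,1)$ is generated by the $\bt(\alpha)$ and by the copy of $\SL_2$ acting on $\tau$. It preserves $\HH_t$. We identify $\U(1,1)$ with $\{(h,\alpha)\in\GL_2\times K^\times:\det h=\Nm\alpha\}/\mathbf G_m$, so that $\bt(\alpha)=(\diag(\Nm\alpha,1),\alpha)$. Let $\sw_1$ be the Weyl element of this $\SL_2$. Let $\sw_2$ be the Weyl element acting by
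\[
(\tau,z,\tau')\mapsto(\tau-\Nm z/\tau',\,-z/\tau',\,-1/\tau'),
\]
and put $\sw_0=\sw_2\sw_1$.

\section{Non-vanishing of twisted $L$-values modulo $\ell$}\label{nonvan}

\begin{lemma}\label{moves}
Let $p$ be a prime, $M$ a multiple of $4p$, and $M'$ the prime-to-$p$ part of $M$. Let $b_0\equiv1\pmod{M'}$ be a power of $p$ divisible by $M/M'$. Let $(a,b)\equiv(1,b_0)\pmod{Mb_0}$ be a pair of coprime integers. By repeatedly adding to one entry a multiple of $M$ times the other, one can reach a pair $(y,p^i)$ with $i$ arbitrarily large.
\end{lemma}

\begin{proof}
Arrange that $a>1$, and write $b=b_0\beta$. We may change $\beta$ modulo $Ma$. So we may assume that $|\beta|$ is a prime larger than $a$, and that the sign of $\beta$ is the Jacobi symbol $(\beta/a)$. Let $d=\#(\Z/a)^\times$.

The closure of $a^\Z$ in $\prod_{l\mid M\beta}\Z_l^\times$ is open. Choose a prime $c>d$ such that $-c\equiv a\pmod{M\beta}$, such that $-c$ generates this closure, and such that $c\equiv-1$ modulo each prime factor of $d$ not dividing $M$. Then $c(c-1)/2$ is odd and prime to $d$. Since $a\equiv\beta\equiv1\pmod4$, quadratic reciprocity gives
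\[
(\beta/c)=(-a/|\beta|)=\operatorname{sgn}(\beta)\,(\beta/a)=1 .
\]
Hence the order of $\beta$ in the finite group $\Z_c^\times/\ov{b_0^\Z}$ is prime to $d$. Let $f\equiv1\pmod d$ be a positive multiple of this order. Now replace in turn $b$ by $b_0\beta^f$, then $a$ by a power of $-c$ congruent to it modulo $Mb_0\beta^f$, and finally $\beta^f$ by a large power of $b_0$ congruent to it modulo that power of $c$.
\end{proof}

Call a modular symbol $\Psi$ modulo $\varpi$, of weight $k$ and level prime to $\ell$, \emph{good} if it is non-zero and $T_l\Psi=a_l\Psi$ for all primes $l\equiv1$ modulo some integer.

\begin{lemma}\label{symb}
Let $p\neq\ell$ and let $M$ be a positive integer. Given fewer than $\ell$ pairs $(\Psi,P)$ consisting of a good symbol and a non-zero polynomial, and a constant for each pair, there are $y\equiv1\pmod{M\ell}$ and arbitrarily large $p^i\equiv1\pmod\ell$ such that every $\Psi\{y/p^i,\infty\}(P)$ differs from its constant.
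\end{lemma}

\begin{proof}
Enlarge $M$ to a multiple of $4p\ell$ and of all the levels, and fix $b_0$ as above. For $\gamma\in\Gamma(M)$ the value $h(\gamma)=\Psi\{\gamma x,x\}(P)$ does not depend on the cusp $x$. So $h$ is a homomorphism which kills parabolic elements.

We claim that $h\neq0$ on $\Gamma(Mb_0)$. Otherwise it vanishes there for every $P$, because the polynomials of degree at most $n$ form an irreducible representation of $\SL_2(\mathbf F_\ell)$. Then $\Psi$ comes from a function on the cusps of $\Gamma(Mb_0)$. This gives $a_l\equiv2$ for all primes $l\equiv1$ modulo a suitable integer, contrary to the absolute irreducibility of $\ov\rho_\phi$.

Each pair therefore excludes at most one coset of a subgroup of index at least $\ell$ in $\Gamma(Mb_0)$. So some cusp $\gamma(1/b_0)$ gives values different from all the constants. The moves of Lemma \ref{moves} are parabolic elements of $\Gamma(M)$, and do not change these values.
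\end{proof}

For a Dirichlet character $\chi$ put $L^S(\phi/K,\chi,s)=L^S(\phi\otimes\chi,s)L^S(\phi\otimes\chi\chi_K,s)$.

\begin{prop}\label{unit}
There are characters $\chi$ of $3$-power order and arbitrarily large $3$-power conductor such that $L^S(\phi/K,\chi,l)\doteq\pi^{2l}\Omega$ for both $l=k-1$ and $l=j$.
\end{prop}

\begin{proof}
We work modulo $\varpi$. Let $u_x$ denote translation by $x$ and put $\delta_p=1-p^{-1}\sum_{a\bmod p}u_{a/p}$. If $\Psi$ is good and an eigenvector of $T_p$ (or $U_p$) with a nebentypus, then $\Psi|\delta_p\neq0$. Indeed, otherwise $\Psi$ is fixed by $u_{1/p}$, and the Hecke relation expresses $\Psi|\diag(1,p)$ through $\Psi$ and $\Psi|\diag(p,1)$. By induction $\Psi$ is then fixed by all $u_x$ with $x\in\Z[1/p]$. This contradicts Lemma \ref{symb} for $P=1$. It follows that
\begin{equation}\label{depl}
\Psi^\pm\Big|\prod_{p\mid3D}\delta_p\neq0 .
\end{equation}

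Each of our four $L$-values corresponds to a symbol $\Psi$, which is $\Psi^\pm$ or $\sum_{a\bmod D}\chi_K(a)\Psi^\pm|u_{a/D}$. For a given $l$ the two symbols involve opposite signs. Put $\Lambda(x)=\Psi\{x,\infty\}((z-x)^{l-1})$. If $\chi$ has $3$-power order and conductor $3^i$, Birch's formula shows that the twisted $L$-series at $l$, divided by $\pi^l\Omega^\pm$, is a unit times
\begin{equation}\label{birch}
\sum_{y\bmod3^i,\ y\equiv1\,(3)}\ov\chi(y)\Lambda(y/3^i).
\end{equation}
Removing the Euler factors at $S$ changes this by a unit when $i$ is large.

Let the residue field $\mathbf F$ contain exactly $3^c>1$ roots of unity of $3$-power order, and let $\zeta$ generate them. Roots of unity of larger $3$-power order have trace zero to $\mathbf F$. Suppose that $i\geq2c$, that $\ov\chi(1+3^{i-c})\equiv\zeta$, and that \eqref{birch} vanishes. Multiplying by $\chi(y)$ and taking the trace gives
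\begin{equation}\label{trace}
\Psi_\zeta\{y/3^i,\infty\}\bigl((z-y/3^i)^{l-1}\bigr)=0\quad\text{for all }y\equiv1\ (3^c),
\end{equation}
where $\Psi_\zeta=\sum_{a\bmod 3^c}\zeta^a\Psi|u_{a/3^c}$.

The symbol $\Psi_\zeta$ is good. For the diamond operators and $z\mapsto-z$ replace $\zeta$ by $\zeta^{\pm a^2}$, hence by any other generator. So $\Psi_\zeta=0$ would give $\Psi|\delta_3=0$. As twisting twice by $\chi_K$ is a unit times $\prod_{p\mid D}\delta_p$, this contradicts \eqref{depl}. Lemma \ref{symb}, applied to the four pairs $(\Psi_\zeta,(z-1)^{l-1})$, now provides large $i$ for which all four relations \eqref{trace} fail.
\end{proof}

\section{Hermitian differential forms}\label{forms}

\subsection{Weights and harmonic forms}
The vector $\tilde Z=q(Z)e_1+Z+e_1'$ is isotropic. A \emph{section of weight $(\kappa,n)$} is a function $y(\zeta,\eta)$ of a non-zero $\zeta\in\C\tilde Z$ and an isotropic vector $\eta\in\zeta^\perp/\zeta$. It is homogeneous of degree $-\kappa$ in $\zeta$, and a homogeneous polynomial of degree $n$ in $\eta$. This defines a homogeneous holomorphic bundle on $\HH$, on which we let positive scalars act trivially.

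A \emph{form of degree $i$} is a smooth $(0,i)$-form on $\HH\times\tilde U(\Af)$ with values in this bundle, invariant under $\tilde U(\Q)$ and an open compact subgroup. It is a form on $U$ if $\Af^\times$ acts trivially. Holomorphic forms of weight $(\kappa,0)$ are hermitian modular forms of weight $\kappa$. Define the scalar form
\[
y^\flat=y(\tilde Z,\,e_2-\tau e_1).
\]
Under $\mJ$ it transforms with weight $\kappa-n$ in $\tau$.

Suppose that $y$ has uniform moderate growth, and let $y_P$, $y_Q$ be its constant terms. At points with $\im Z=te_2+ve_2'$ and $t,v\geq\frac12$, the standard estimates \cite[I.2]{MW} read
\begin{equation}\label{decay}
\begin{aligned}
y-y_P&\ll(tv)^C\min(t,v)^{-A},\\
y,\ y_P&\ll(tv)^C\min(t/v,v/t)^A\qquad\text{if }y_Q=0 .
\end{aligned}
\end{equation}
Here $A$ is arbitrary and $C$ is independent of $A$. Moving $Z$ by $\bu(\xi/\sqrt v)$ costs a power of $1+|\xi|$.

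Fix a level $\mK=\mK_\Sigma\prod_{p\notin\Sigma}U(\Z_p)$. Let $\mS$ be the space of square-integrable harmonic forms on $U$ of degree $1$, weight $(w+1,n)$ and level $\mK$. In this weight the Laplacian is, up to a factor, the Casimir operator minus its value at the infinitesimal character
\begin{equation}\label{infchar}
\tfrac12\,(m-1,\ j,\ -j,\ 1-m).
\end{equation}
By \cite{BG}, $\mS$ is finite-dimensional and is spanned by forms belonging to discrete automorphic representations $\Pi$. Let $\mathcal F$ be the finite-dimensional representation with infinitesimal character \eqref{infchar}.

\begin{lemma}\label{cusp}
If $\Pi$ contributes to $\mS$, then $\Pi$ is cuspidal, $\Pi_\infty$ is in the discrete series, and $\Pi_\infty\otimes\mathcal F$ has relative Lie algebra cohomology of type $(3,1)$.
\end{lemma}

\begin{proof}
By Kostant's theorem our bundle is a summand of $\Omega^3_\HH\otimes\mathcal F$ as a representation of the maximal compact subgroup. Since $\Pi_\infty$ is unitary with the right Casimir eigenvalue, the last assertion follows. By \cite{VZ}, $\Pi_\infty$ is a module $A_{\mathfrak q}(\lambda)$ whose Levi subgroup $L$ fixes the highest weight. The gaps in \eqref{infchar} are $w-1,j,w-1$, and they are not all $1$ because $k\geq4$. So $L$ is a product of groups $\U(1)$, $\U(2)$ and $\U(1,1)$. With one factor $\U(1,1)$ the cohomology lies in odd degrees, and with two it has types $(p,p)$. Hence $L$ is compact and $\Pi_\infty$ is in the discrete series. A discrete automorphic representation which is tempered at infinity is cuspidal \cite{Wallach}.
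\end{proof}

\subsection{A Fourier--Jacobi period}
For $x\in K$ put $T_x=e_2'-x+\Nm x\,e_2$, so that $-(T_x,Z)=\tau'+(x,z)+\tau\Nm x$. Let $B_x$ be the pull-back of the area form $4e^{-4\pi|\xi|^2}d^2\xi$, of total mass $1$, under $\xi=\sqrt v\,(x_1+x)$. Let $dZ$ be the holomorphic volume form. For a Schwartz function $\varphi_K$ on $K\otimes\Af$ set
\[
\vartheta_{\varphi_K}=\sum_{x\in K}\varphi_K(x)\,e(-(T_x,Z)),\qquad
\beta_{\varphi_K}=\sum_{x\in K}\ov{\varphi_K(x)}\,e((T_x,Z))\,dZ\wedge B_x .
\]
The Jacobi theta function $\vartheta$ has weight $1$ and transforms by the Weil representation $\omega$. In this representation $\bu(x)$ translates by $x$, the element $\bn(X)$ multiplies by $\psi(-(T_x,X))$, and $\omega(\bt(\alpha))\varphi_K(x)=|\alpha|_K^{1/2}\varphi_K(\ov\alpha x)$.

\begin{lemma}
The form $\beta_{\varphi_K}$ is closed of type $(4,2)$. If $\gamma\in\mJ(\Q)$ and $\vartheta_{\varphi_K}|_1\gamma=\vartheta_{\varphi_K'}$, then $\beta_{\varphi_K}|_{-3}\gamma=\beta_{\varphi_K'}$.
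\end{lemma}

\begin{proof}
Each term is closed, and the transformation law holds termwise for $N_Q$ and for $\bt(\alpha)$. For $\SL_2$, put $\delta=dx_2+\ov\tau\,dx_1$. Modulo holomorphic differentials, $d\xi=\frac{i}{2\sqrt v}\bigl(\delta+\frac12(x_1+x)d\ov\tau\bigr)$. Hence $\beta_{\varphi_K}$ is a fixed linear combination of
\[
v^{-1}e^{4\pi t}\,\ov\vartheta\ dZ\wedge\delta\wedge\delta\qquad\text{and}\qquad
v^{-1}e^{4\pi t}\,dZ\wedge(\ov{\vartheta'}\wedge\delta)\wedge d\ov\tau .
\]
Here $\vartheta'$ is the vector-valued theta function of weight $2$ obtained by inserting $x_1+x$ in the sum, and vectors are multiplied by the area form. Since $\delta$ transforms by $(c\ov\tau+d)^{-1}$ and $dZ$ by $(c\tau+d)^{-4}$, both expressions have weight $-3$.
\end{proof}

Let $\chi$ be a character of $3$-power order and conductor. A \emph{test datum} consists of the following.
\begin{itemize}
\item An admissible $\varphi_K$ which is standard outside $S$.
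\item A holomorphic Eisenstein series $F_\chi$ of weight $j$ in the representation induced from $\chi|\cdot|^{s_1}$ and $\chi^{-1}\chi_K|\cdot|^{-s_1}$. It is formed from the Godement section $\otimes f_p$ of an admissible function, standard outside $S$, and normalized as in Fact \ref{hecke}.
\item An integral linear combination $\varrho$ of elements of $U(\Q_S)$.
\end{itemize}
Put $\beta(Z,h)=F_\chi(\tau,h)\,\beta_{\omega(h)\varphi_K}(Z)$ for $h\in\mJ(\Af)$. If $y$ has weight $(w+1,n)$, then $y^\flat$ has weight $3-j$, so $y^\flat\wedge\beta$ is $\mJ(\Q)$-invariant.

\begin{definition}
For a form $y$ on $U$ of degree $1$ and weight $(w+1,n)$, set
\[
\mP(y)=\int_{\mJ(\Q)\backslash\HH_t\times\mJ(\Af)}(\varrho y)^\flat\wedge\beta .
\]
We truncate the integral at height $R$ in the cusps of $\U(1,1)$ and let $R\to\infty$.
\end{definition}

\begin{prop}\label{period}
Suppose that the conductor of $\chi$ is sufficiently large in terms of $\mK$.
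\begin{enumerate}
\item[(i)] $\mP$ is defined and continuous on forms of level $\mK$ and uniform moderate growth. It kills $\db y'$ for every such form $y'$ of degree $0$. For closed $y$ it is independent of $t$.
\item[(ii)] Let $y$ be closed, of level $\mK$, and a smooth vector in $L^2$. If its projection to $\mS$ is zero, then $\mP(y)=0$.
\end{enumerate}
\end{prop}

\begin{proof}
(i) Consider a point $\bt(\alpha)\kappa$ of $\U(1,1)(\A)$, with $\kappa$ in the maximal compact subgroup and $|\alpha|_K\to\infty$. Up to an exponentially small error we may replace $F_\chi$ by its constant term. Integration over the unipotent radical of the Borel subgroup of $\mJ$ then leaves only the Fourier coefficient of $\varrho y$ of index $T_0$. It is evaluated at $\bt(\alpha)\bu(x)\kappa$ and integrated against a Schwartz function of $x\in\A_K$.

Let $Q'$ be the stabilizer of $\langle e_1,e_2'\rangle$. Up to a rapidly decreasing error we may now replace $\varrho y$ by $(\varrho y)_{Q'}$. Since $\bt(\alpha)$ is central in the Levi subgroup of $Q'$, this constant term is left invariant under $\bt(\alpha)$ for $\alpha$ in an open subgroup of $(K\otimes\Q_3)^\times$ depending only on $\mK$. The constant term of $F_\chi$ is a sum of two terms transforming by $\chi(\Nm\alpha)^{\pm1}$. These characters are non-trivial on that subgroup, so the main term integrates to zero.

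Thus the integral over the level set of height $R$ decreases rapidly in $R$. The bound involves finitely many growth seminorms of $y$, and the argument applies to forms of degree $0$ as well. Stokes' theorem gives the remaining assertions.

(ii) Let $y_u=e^{-u\square}y$, where $\square$ is the Laplacian. As $\square$ is given by the Casimir operator, $y_u\to0$ in every Sobolev norm. Moreover $y-y_u=\db\int_0^u\db^*y_{u'}\,du'$. Smooth vectors of $L^2$ embed continuously in the functions of uniform moderate growth, so (i) applies.
\end{proof}

\section{A theta lift of degree one}\label{lift}

\subsection{Definition}
For $x\in V\otimes\R$ put
\[
\Upsilon(x)(\tilde Z,\eta)=\frac{(x,\eta)^n\,e^{-2\pi q(x)}}{2\pi i}\ \db\left(\frac{e^{-\pi|(x,\tilde Z)|^2/tv}}{(x,\tilde Z)}\right).
\]
This extends smoothly across $(x,\tilde Z)=0$. It equals $\frac i2(x,\eta)^n\,\db\bigl(\ov{(x,\tilde Z)}/tv\bigr)$ times the Gaussian attached to $Z$. The differentiated factor is linear in the projection $x_+$ of $x$ to the positive subspace at $Z$. For the Weil representation of $\SL_2(\R)$, the highest weight in $\Upsilon$ is therefore $1+(n+1)=k$. That component is the Hermite function whose leading term has $(x_+,\eta)^n$ in place of $(x,\eta)^n$. In particular it depends only on $\eta$ modulo $\tilde Z$.

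Let $\varphi$ be admissible on $V\otimes\Af$ and standard outside $\Sigma$. Let $\Theta$ be the similitude theta lift of $\phi$ for $\Upsilon\otimes\varphi$, pulled back to $\tilde U$. It is a $\db$-closed automorphic form of degree $1$ and weight $(1,n)$, and $\A^\times$ acts on it by $\chi_K^{k+1}=\chi_K^w$. Classically,
\[
\Theta(Z,1)\doteq\int_{\Gamma'\backslash\SL_2(\R)}\sum_{x\in V}\varphi(x)\,(\omega(\sigma)\Upsilon)(x)\ \ov{\phi(\sigma)}\,d\sigma
\]
with $\Gamma'\subset\Gamma_1(N)$ of level prime to $\ell$. Here $\mathrm{SO}(2)$ has volume $1$. If $g$ is trivial at $\ell$, then $\Theta(Z,g)$ has the same shape, with another admissible $\varphi$ and with $\phi$ and $\Gamma'$ rescaled by a rational $\ell$-adic unit. The rescaling does not affect Fact \ref{pet}, and we suppress it.

\subsection{The constant term}
By the tower property \cite{Rallis}, $\Theta_Q$ is a lift to the orthogonal group of $K$. It vanishes, because $\phi$ does not have complex multiplication by $K$. Likewise $\Theta_P$ is the lift to $\GSO(V_1)$ for the Schwartz function obtained by integrating along $e_1$. This lift belongs to the base change $\pi_K$ \cite{Cognet,Roberts}. Thus $\Theta_P$ lies in the normalized induction $\Ind(\pi_K|\det|_K^{-1/2})$.

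For $x\in V_1\otimes\R$ put $u=(x,\im Z)/\sqrt{tv}$. The integral of $\Upsilon(x+a_1e_1)$ over $a_1$ is the $(0,1)$-part of
\[
\Upsilon_1(x)=(x,\eta)^n\,e^{-2\pi q(x)-\pi u^2}\,du .
\]
Here we identify $\tilde Z^\perp/\tilde Z$ with $V_1\otimes\C$, so that $e_2-\tau e_1$ becomes $e_2$. Hence $\Theta_P(\cdot,g)$ is the $(0,1)$-part of a closed, rapidly decreasing form $\mu$ on the hyperbolic $3$-space of rays $\R_{>0}\im Z$.

Let $\varphi_1$ be the finite Schwartz function on $V_1$. Let $\hat\varphi_1(a,c,x_0)$ be the Fourier transform of $\varphi_1(ae_2+x_0+be_2')$ in $b$. Then $\SL_2$ acts linearly on $(a,c)$. For a Whittaker function $\xi$ of $\phi$ at $p$ put
\[
\mW_p(\varphi_1,\xi)=\int_{\{\left[\begin{smallmatrix}1&*\\&1\end{smallmatrix}\right]\}\backslash\SL_2(\Q_p)}(\omega(\sigma)\hat\varphi_1)(0,1,1)\,\ov{\xi(\sigma)}\,d\sigma .
\]
This equals $1$ for standard data.

\begin{lemma}\label{const}
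\begin{enumerate}
\item[(i)] For $\ell$-integral $x\in K$, the integral of $\mu(e_2)$ from the cusp $e_2$ to the cusp $T_x$ lies in $\Omega\Zl$.
\item[(ii)] The Fourier coefficient of $\mu$ along $\bu'$ for the character $e((x,1))$ is $dF\cdot\prod_p\mW_p$, where $F$ is independent of the finite data. At the point $e_2+x+(\Nm x+H^2)e_2'$ and on the vector $\eta=e_2+\zeta+\Nm\zeta\,e_2'$, the value of $F$ is $e((x,1))F_H(\zeta-x)$. Here $F_H$ is a polynomial of degree at most $2n$ whose coefficients are continuous for $H\geq0$ and are $O(e^{-H})$. Finally $F_0(0)\doteq\pi^{2-2k}$.
\end{enumerate}
\end{lemma}

\begin{proof}
On the geodesic $e_2+H^2e_2'$ put $p_+=aH-b/H$. Then $du=-p_+\,dH/H$ and
\[
(x_+,\eta)=\tfrac12Hp_++(x_0,\zeta)-\tfrac12H^{-1}p_+\Nm\zeta .
\]
Put $\rho=a+ic$. The Fourier transform in $b$ takes the Hermite function with leading term $p_+^l$ to $H(H\rho)^le^{-\pi H^2|\rho|^2}$. So, up to sign, the weight $k$ part of $\hat\Upsilon_1$ along the geodesic is
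\begin{equation}\label{ft1}
H^2\rho\,\bigl(\tfrac12H^2\rho+(x_0,\zeta)-\tfrac12\rho\,\Nm\zeta\bigr)^n\,e^{-\pi H^2|\rho|^2-2\pi\Nm x_0}\,\frac{dH}H,
\end{equation}
where monomials in $x_0$ are to be replaced by Hermite polynomials. For $\zeta=0$ its integral over $H$ is
\begin{equation}\label{ft2}
(k-2)!\,(2\pi)^{1-k}\ \ov\rho^{\,1-k}\,e^{-2\pi\Nm x_0}.
\end{equation}
Since $k-1\geq3$ we may sum this over $(a,c,x_0)$. The sum is a binary theta series times an Eisenstein series as in Fact \ref{hecke}. Fact \ref{pet} gives (i) for $x=0$, and translation by $\bu(x)$ gives the general case.

Unfolding the sum over $(a,c)\neq0$ gives the product in (ii). Its archimedean factor is a closed form. Along the geodesic it is the integral of \eqref{ft1}, taken at $\rho=iy^{-1/2}$ and $x_0=y^{1/2}$, against $y^{(k-3)/2}e^{-2\pi y}dy$. Its coefficients are bounded by integrals
\[
H^{1+l}\,dH\int_0^\infty y^{l'}e^{-4\pi y-\pi H^2/y}\,\frac{dy}y,\qquad l,l'\geq0 .
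\]
These are integrable at $H=0$ and are $O(e^{-2H})$ at infinity. Let $F$ be the primitive which vanishes at the cusp $e_2'$. By \eqref{ft2}, $F_0(0)\doteq\pi^{1-k}\int_0^\infty y^{k-2}e^{-4\pi y}dy\doteq\pi^{2-2k}$.
\end{proof}

\subsection{Fourier--Jacobi coefficients}
Let $\Theta_\nu$ be the component of $\Theta(\cdot,g)$ on which $\bn(ce_2)$ acts by $e(\nu c)$. Take the Fourier transform $\hat\varphi$ of $\varphi$ in $(a_1,a_2)$, with dual variables $(c_1,c_2)$. Its arguments are $x_0\in K$ and $M=\left[\begin{smallmatrix}-c_1&c_2\\-b_1&b_2\end{smallmatrix}\right]$. The two copies of $\SL_2$ act on $M$ from the left and from the right, and $\Theta_\nu$ collects the terms with $\det M=\nu$.

\begin{lemma}\label{fj}
Let $\nu>0$. In the coordinates \eqref{coord}, and modulo $\db t$, the form $e^{2\pi\nu t}\Theta^\flat_\nu$ decreases rapidly at the cusps of the $\tau$-curve, uniformly for $t\geq1$. As $t\to\infty$ it tends to a unit multiple of
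\begin{equation}\label{limit}
\sum_{M\in\Gamma'\backslash\{\det M=\nu\}}\nu^{k-1}v^{k-2}\,\ov{j(M,\tau)^{-k}\phi(M\tau)}\ e^{2\pi\nu t}\vartheta_M(Z)\,d\ov\tau .
\end{equation}
Here $j(M,\tau)=b_2-b_1\tau$. The function $\vartheta_M$ is holomorphic and is $\SL_2$-equivariant of weight $1$. For $M=\left[\begin{smallmatrix}a&b\\0&d\end{smallmatrix}\right]$,
\[
\vartheta_M(Z)=d^{-1}\sum_{x_0\in K}\hat\varphi(M,x_0)\,e\bigl(\nu\tau'-a(x_0,z)+\Nm x_0\cdot M\tau\bigr).
\]
\end{lemma}

\begin{proof}
Put $A=a_1+ia_2$, $B=b_1+ib_2$ and $C=c_1+ic_2$. At $Z=ite_2+ie_2'$ the $d\ov\tau$-component of $\Upsilon^\flat$ is
\[
-\tfrac1{4t}(iB)^n(A-tB)\,e^{-2\pi\Nm x_0-\pi|A|^2/t-\pi t|B|^2}.
\]
Since $|B|^2+|C|^2=2\det M+|C-iB|^2$, its Fourier transform on $\det M=\nu$ is
\[
\tfrac14i^n\,B^n(B-iC)\,e^{-2\pi\Nm x_0}\,e^{-2\pi\nu t}\cdot t\,e^{-\pi t|C-iB|^2}.
\]
The $d\ov z$-components have a linear form in $x_0$ in place of $t(B-iC)$.

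Unfold the integral defining $\Theta_\nu$ into finitely many integrals over $\SL_2(\R)$. The function $te^{-\pi t|C-iB|^2}$ is an approximate identity with Gaussian tails. Its mass tends to $1/\nu$ and concentrates at $\sigma=M\tau$. It is integrated against the product of $\ov\phi$ and a theta function of $K$, which is rapidly decreasing. This gives the uniform decay, and shows that the $d\ov z$-components tend to zero. At the point of concentration we have $B-iC=2B$ and $|B|^2=\nu$, which gives the power of $\nu$ in \eqref{limit}. Finally, for triangular $M$ the element $\bn(ce_2+x_2)\bu(x_1)$ replaces $x_0$ by $x_0-dx_1$ and multiplies by $e\bigl(\nu c-a(x_0,x_2)+b(x_0,x_1)-bd\,\Nm x_1\bigr)$. This gives $\vartheta_M$.
\end{proof}

\section{Eisenstein series and theta series}\label{eis}

\subsection{The form $\Xi$}
Let $\mV$ be a positive definite hermitian space of dimension $w$. For $w\geq3$ take the standard one. For $w=2$ take the one which is split at every finite prime except $r$. In both cases $\mV$ has a self-dual lattice outside $\Sigma$.

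Choose a unitary Hecke character $\chi_0$ of $K$ extending $\chi_K^w$, and twist the associated Weil representation of $U$ on $\mV^2$ by $\chi_0(\alpha)$. This gives a representation of $\tilde U$ which does not depend on $\chi_0$. An admissible Schwartz function, standard outside $\Sigma$, yields a holomorphic theta series $\theta$ of weight $(w,0)$. The Fourier coefficients of $\theta(\cdot,g)$ are integral for all $g$ trivial at $\ell$. The group $\A^\times$ acts by $\chi_K^w$, and $\mm(a)$ acts on $\theta_P$ by $|\det a|_K^{w/2}$. Hence
\[
\Xi=\Theta\,\theta
\]
is a closed form on $U$ of weight $(w+1,n)$, and $\Phi=\Theta_P\theta_P$ lies in
\[
\Pi(\phi)=\Ind_P^U\bigl(\pi_K|\det|_K^{s_0}\bigr).
\]

We take factorizable data. Let $W^+=\prod W^+_p$ be the Whittaker functional of $\pi_K$ for $\bu'$, factored as in Lemma \ref{const}. Let $W_p^-$ be the translate of $W^+_p$ by the Weyl element of $\GL_2$. For a local section $\Phi_p$ put
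\[
\W^\pm_p(g)=\int_{V_1\otimes\Q_p}W_p^\pm\bigl(\Phi_p(\sw_0\bn(X)g)\bigr)\,\psi((T_0,X))\,dX .
\]
Then $\W_p^-$ is Jacquet's Whittaker function of $\Phi_p$.

\begin{lemma}\label{data}
The Schwartz functions defining $\Theta$ and $\theta$ can be chosen so that, for all $p\in\Sigma$, the integrand of $\W^-_p(1)$ has compact support and $\W_p^-(1)\doteq1$.
\end{lemma}

\begin{proof}
We first choose $\varphi_1$ and $\xi$ with $\mW_p(\varphi_1,\xi)\doteq1$. We allow $\xi$ to be an integral combination of $\SL_2(\Q_p)$-translates of the newvector, since such translations can be moved to the Schwartz function on $V$ at the end. Let $\hat\varphi_1$ be the characteristic function of
\[
p^{c'}\Z_p\times(1+p^c\Z_p)\times(1+p^c\Oo_K\otimes\Z_p),\qquad c'\gg c\gg0 .
\]
Then $\mW_p(\varphi_1,\xi)\doteq\ov{\xi(1)}$, and $q$ is a non-zero square on the support of $\varphi_1$. We use this function and the newvector, unless $w=2$ and $p=r$.

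In that case let $\xi$ have Kirillov function $\mathbf 1_{r\Z_r^\times}$. It is an integral combination of unipotent translates of the newvector, as $a_r$ is a unit. With $a=a_rr^{(1-k)/2}$, the local gamma factor of $\phi$ is
\[
\frac{1-aX-X^2}{1+a(rX)^{-1}-(rX)^{-2}}=-X^2-a(1-r^{-1})X+\cdots .
\]
So the Weyl translate of $\xi$ takes a unit value at $r^{-2}$, and $\xi(\sigma)$ is a unit for some $\sigma\in\SL_2(\Q_r)$. By the invariance of $\mW_r$ there is an integral $\varphi_1$ with $\mW_r(\varphi_1,\xi)\doteq1$. Invariance under unipotent matrices lets us restrict $\varphi_1$ to the set where $q\in r\Z_r^\times$.

Compose $\varphi_1$ with an isometry, so that $W^-_p$ is a unit on the lift of $\varphi_1\circ\sw_0^{-1}$. Choose $\lambda\in\Q_p$ so large that $q(\lambda x+T_0)/q(x)$ is a square on the support of $\varphi_1$, and put $\mathcal T=\lambda\operatorname{supp}\varphi_1+T_0$. In every case the matrices in $\mathcal T$ are non-degenerate and are represented by $\mV\otimes\Q_p$. The Gram matrix map is a submersion above them. We can therefore choose the integral Schwartz function for $\theta$ so that the local factor of $\theta_P(\sw_0\bn(X))$ is a unit times $\int_{\mathcal T}\psi(-(T,X))\,dT$. This function of $X$ has compact support.

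Finally put
\[
\varphi_p(a_1e_1+x+b_1e_1')=\psi(-\lambda a_1)\mathbf 1_{\mathfrak a}(a_1)\mathbf 1_{\mathfrak b}(b_1)\varphi_1(x),
\]
with $\mathfrak a$ a large ideal and $\mathfrak b$ a small one. For $X$ in the above support, $\bn(X)$ multiplies $\varphi_p$ by $\psi(\lambda(x,X))$. By Fourier inversion, $\W_p^-(1)$ is a unit times the value of $W_p^-$ on the lift of $\varphi_1\circ\sw_0^{-1}$.
\end{proof}

We fix these data and a level $\mK$ for them. Let $\mH$ be the spherical Hecke algebra of $U$ over $\Oo$ at the primes outside $\Sigma\cup\{\ell\}$. Let $\lambda_\phi:\mH\to\Oo$ be the character by which it acts on $\Pi(\phi)$.

\subsection{$\ell$-integrality of the period of $\Xi$}

\begin{prop}\label{integral}
For every test datum and every $T\in\mH$ one has $\mP(T\Xi)\in\Omega\Zl$.
\end{prop}

\begin{proof}
Write $\varrho T$ as a combination of cosets $g\mK$. Group them into orbits under an open compact subgroup of $\mJ(\Af)$ which is standard outside $S$ and a small pro-$p$ group at each $p\in S$. Unfolding each orbit to its stabilizer expresses $\mP(T\Xi)$ as an integral combination of integrals
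\[
\int_{\Gamma_\mJ\backslash\HH_t}\Theta^\flat\,\theta\wedge F_\chi\,\beta_{\varphi_K}.
\]
Here $\Gamma_\mJ\subset N_Q\rtimes\SL_2$ is a neat congruence subgroup of level prime to $\ell$, and all the data are admissible. By \eqref{decay} the integral converges absolutely and is independent of $t$. We expand $\theta=\sum_{\nu\geq0}\theta_\nu$ by Fourier--Jacobi index and let $t\to\infty$. Note that $e^{2\pi\nu t}\theta_\nu$ and $e^{-2\pi t}\beta_{\varphi_K}$ do not depend on $t$, and that $\theta_\nu$ pairs only with $\Theta_{1-\nu}$.

\emph{The terms $\theta_\nu$ with $\nu>1$.} Their sum is $O(e^{-2\pi(1+\varepsilon)t})$ for some $\varepsilon>0$. By \eqref{decay} their contribution tends to zero.

\emph{The term $\theta_1$.} By \eqref{decay}, a compact part of the $\tau$-curve contributes nothing in the limit. Move a cusp to infinity. On $v\geq1$ the two estimates \eqref{decay} together show that $\Theta-\Theta_P$ decreases rapidly in $tv$, so we may replace $\Theta$ by $\Theta_P$. Integration over $\re Z$ pairs the coefficient of $\theta$ at $T_x-ce_2$ with the $c$-th coefficient of $F_\chi$. Positivity forces $c=0$. What remains is a finite integral combination of integrals $\int_{v\geq v_0}\mu(e_2)\wedge B_x$. For fixed $\xi$ the path of integration ends at the cusp $T_x$, and its initial point tends to the cusp $e_2$ as $t\to\infty$. So the limit lies in $\Omega\Zl$ by Lemma \ref{const}(i).

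\emph{The terms $\theta_{1-\nu}$ with $0<\nu\leq1$.} There are finitely many. By Lemma \ref{fj} we may substitute \eqref{limit}. Integration over the fibre above $\tau$ turns $\vartheta_M\theta_{1-\nu}F_\chi\beta_{\varphi_K}$ into $F_M(\tau)\,d\tau$, where
\[
F_M(\tau)\doteq F_\chi(\tau)\sum_x\ov{\varphi_K(x)}\,e(-\tau\Nm x)\cdot\bigl(\text{coefficient of }e(\tau'+(x,z))\text{ in }\vartheta_M\theta_{1-\nu}\bigr).
\]
Here $x$ runs over $K$ modulo a lattice. This is a holomorphic modular form of weight $j+w=k$. The substitution $\sigma=M\tau$ shows that the contribution is a unit times $\langle F,\phi\rangle_{\Gamma'}$, where
\[
F(\sigma)=\sum_M\nu^{-1}j(M,M^{-1}\sigma)^kF_M(M^{-1}\sigma)\in M_k(\Gamma').
\]
Now $M$ runs over matrices of determinant $\nu$ modulo the image of $\Gamma_\mJ$ in $\SL_2$.

It remains to see that $F$ is integral, even when $\ell\mid\nu$. Sorting the $M$ by cusps, we may assume that $M=\left[\begin{smallmatrix}a&b\\0&d\end{smallmatrix}\right]$ with $\ell$-integral entries. Then $b$ runs modulo $a$ times the width of the cusp, and the summand is $a^{-1}d^{k-2}(dF_M)((d\sigma-b)/a)$. The series $dF_M$ is an integral combination of terms $\hat\varphi(M,x_0)e(\Nm x_0\cdot\sigma)e(c\tau)$ with $c$ being $\ell$-integral. The function $\hat\varphi(M,x_0)$ is periodic in $b$, with period an $\ell$-adic unit. So the sum over $b$ is divisible by $a$. Thus $F$ has integral coefficients, and Fact \ref{pet} applies.
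\end{proof}

\subsection{The Eisenstein series}
Extend $\Phi$ to a flat section $\Phi_s$ of $\Ind(\pi_K|\det|_K^s)$. At infinity this means multiplying by $(tv)^{s-s_0}$. Let $\mE_s$ be the associated Eisenstein series. It is meromorphic in $s$, its constant term along $Q$ vanishes, and its poles in $\re s>0$ are simple with square-integrable residues \cite{MW}.

\begin{lemma}\label{L2}
The series $\mE_s$ is holomorphic at $s_0$. The form $\mE=\mE_{s_0}$ is $\db$-closed, and $\Xi-\mE$ is a smooth vector in $L^2$.
\end{lemma}

\begin{proof}
The infinitesimal character of $\Pi(\phi)$ is \eqref{infchar}. A residue at $s_0$ would thus be harmonic, hence cuspidal by Lemma \ref{cusp}, hence zero.

By \eqref{decay}, both $\Xi-\Theta_P\theta_P$ and $\mE-\mE_P$ are rapidly decreasing on Siegel sets, with all their derivatives. The difference $\mE_P-\Phi$ is cuspidal on the Levi subgroup with exponent $-s_0<0$. So $\Xi-\mE$ and its derivatives are square-integrable.

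Since $\db\Phi_s=(s-s_0)\,\db\log(tv)\wedge\Phi_s$, the form $\db\mE$ is the residue at $s_0$ of an Eisenstein series of degree $2$. So it is square-integrable and harmonic. It also equals $\db(\mE-\Xi)$, which is orthogonal to harmonic forms. Hence it is zero.
\end{proof}

\subsection{The period of the Eisenstein series}

\begin{thm}\label{formula}
For every $\chi$ there is a test datum such that
\[
\mP(\mE)\doteq\frac{L^S(\phi/K,\chi,k-1)}{\pi^{2k-2}}\cdot\frac{L^S(\phi/K,\chi,j)}{\pi^{2j}}\cdot\frac{\pi^{m+2w}}{L^\Sigma(\Sym^2\phi,m)\,L^\Sigma(\chi_K^w,w)} .
\]
\end{thm}

\begin{proof}
By \eqref{decay}, $\mP(\mE_s)$ converges absolutely and is meromorphic in $s$. We compute it for $\re s$ large and then let $s$ decrease to $s_0$. We write $\chi$ also for $\chi\circ\Nm$, and put $u=s-s_1+\frac12$.

\emph{Step 1: unfolding.} The cosets in $P(\Q)\backslash U(\Q)$ correspond to the isotropic lines in $V$. The lines in $\langle e_1,e_2\rangle$ contribute only to Fourier--Jacobi index $0$. The other lines form a single $\mJ(\Q)$-orbit, that of $\Q e_2'=\sw_2^{-1}\Q e_1$. Its stabilizer consists of the elements $\bt(\alpha)\bn(z+be_2')$, and $\sw_2\bn(z)\sw_2^{-1}=\bu'(z)$. Integration over $z$ and $b$ matches the $x$-th Fourier coefficient of the cusp form on the Levi subgroup with the $x$-th term of $\beta$ and the $\Nm x$-th coefficient of $F_\chi$. The torus permutes the $x\in K^\times$ simply transitively. We obtain $\mP(\mE_s)\doteq Z_\infty(s)\prod_pZ_p(s)$, where
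\begin{align*}
Z_p(s)&=\int_{\{\bn(be_2')\}\backslash\U(1,1)(\Q_p)}A_p(h)\,W_{f_p}(h)\,dh,\\
A_p(h)&=\iint W_p^+\bigl((\varrho\Phi_s)_p(\sw_2\bn(ce_2)\bu(x)h)\bigr)\,\psi(-c)\,\ov{\omega(h)\varphi_K(x+1)}\,dc\,dx .
\end{align*}
Here $W_{f_p}$ is the Jacquet integral of $f_p$. The Iwasawa decomposition bounds the global function $A(\bt(\alpha)\kappa)$ by a multiple of $\prod_{\mathfrak v}\min(|\alpha|_{\mathfrak v},|\alpha|_{\mathfrak v}^{-1})^{\re s-C}$, the product being over the places of $K$. This justifies the unfolding for large $\re s$.

\emph{Step 2: the archimedean integral.} Put $v'=\im\tau'$, and write $z=x'+\tau'x''$ with $x',x''\in K\otimes\R$. With $\xi=\sqrt v\,(x_1+1)$ we have
\[
v'=t+|\xi-\sqrt v|^2,\qquad x''=vx_1/v' .
\]
The matrix $\im\sw_2Z$ has determinant $tv/|\tau'|^2$. It is proportional to $e_2+x'+(\Nm x'+H^2)e_2'$ with $H=|\tau'|\sqrt{tv}/v'$. The element $\sw_2$ takes $e_2-\tau e_1$ to the class of $\pm\tau'^{-1}(e_2+z+\Nm z\,e_2')$. Since $w+1+n=m$, Lemma \ref{const}(ii) gives
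\[
Z_\infty(s)=\int\Bigl(\frac{tv}{|\tau'|^2}\Bigr)^{s-s_0}d\bigl(Y\,d\tau'\wedge B_1\bigr),\qquad
Y=\tau'^{-m}\,e\bigl(-\tau'-\tau'(x'',1)\bigr)\,F_H(\tau'x'').
\]
The integral is over $\re\tau'\in\R$, $\xi\in\C$ and $v>0$. As $|\tau'x''|=H|\xi-\sqrt v|/\sqrt t$, we have
\[
Y\ll_t|\tau'|^{-m}(1+|\xi|+v)^{2n}e^{2\pi|\xi|^2-2\pi v},
\]
while $B_1$ supplies the factor $e^{-4\pi|\xi|^2}$. Integration by parts gives
\[
Z_\infty(s)=-(s-s_0)\int\Bigl(\frac{tv}{|\tau'|^2}\Bigr)^{s-s_0}\Bigl(\frac{dv}v+\frac{2i\,dv'}{\ov{\tau'}}\Bigr)\wedge Y\,d\tau'\wedge B_1,
\]
and this converges for $\re s>s_0$. The part of the integral involving $dv'$ stays bounded as $s\to s_0$, because $\partial v'/\partial v=1-v^{-1/2}\re\xi$. The other part picks out the limit at $v=0$, where $H$ and $x''$ tend to zero. Hence
\begin{equation}\label{arch}
\lim_{s\to s_0}Z_\infty(s)=\pm F_0(0)\int_{\R+iv'}\tau'^{-m}e(-\tau')\,d\tau'=\pm\frac{(2\pi i)^m}{(m-1)!}F_0(0)\doteq\pi^{m+2-2k}.
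\end{equation}

\emph{Step 3: a local identity.} Fix a finite $p$, and form $\W_p^\pm$ from $\varrho\Phi_s$. Put
\[
Z_p^\pm=\int_{\{\bn(be_2')\}\backslash\U(1,1)(\Q_p)}\int\W_p^\pm(\bu(y)h)\,\ov{\omega(h)\varphi_K(y)}\,f_p(h)\,dy\,dh .
\]
We claim that, up to roots of unity,
\begin{equation}\label{local}
Z_p=Z_p^+=\gamma_p(u,\pi_K\otimes\chi^{-1})^{-1}Z_p^- .
\end{equation}
All these expressions are meromorphic in $s$ and in $s_1$, regarded as a variable. Inserting the Jacquet integral gives $Z_p=\int_{\U(1,1)}A_p(\sw_1h)f_p(h)\,dh$, when $\re s_1$ and $\re u$ are large. Now $\omega(\sw_1)$ is the Fourier transform, so $\ov{\omega(\sw_1h)\varphi_K(x+1)}$ is the integral of $\ov{\omega(h)\varphi_K(y)}$ against $\psi(\pm(y,x+1))$. This character is exactly the factor produced by inserting $\bn(\pm y)$ after $\bu(x)$ in $A_p$. Conjugation by $\sw_1$ interchanges the groups $\bu(K)$ and $\bn(K)$. Therefore
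\[
A_p(\sw_1h)=\iiint W_p^+\bigl((\varrho\Phi_s)_p(\sw_0\bn(ce_2+z)\bu(y)h)\bigr)\psi(-c)\,\ov{\omega(h)\varphi_K(y)}\,dc\,dz\,dy .
\]
Integrating over $\bn(be_2')$ gives $Z_p=Z_p^+$.

Next write $h=\bt(\alpha)\kappa$, and move $\bt(\alpha)$ to the left of $\sw_0$. The integral over $\alpha$ in $Z_p^+$ becomes the Hecke integral of $\pi_K\otimes\chi^{-1}$ at $u$. In $Z_p^-$ it becomes the dual Hecke integral at $1-u$. Since $\pi_K$ is tempered, both $Z_p^\pm$ converge absolutely when $0<\re u<1$ and $\re s$ is large. So \eqref{local} follows from the local functional equation for $\GL_2$.

\emph{Step 4: the primes outside $S$.} Here
\[
Z_p^-=f_p(1)\int\W_p^-(\bt(\alpha))\,\chi(\alpha)|\alpha|_K^{s_1-1}\,d^\times\alpha,\qquad f_p(1)=L_p(\chi^2\chi_K,2s_1+1).
\]
By the Casselman--Shalika formula \cite{CS}, $\W_p^-(1)=L_p(2s+1,\pi_K,\mathrm{As})^{-1}$. The ratio $\W_p^-(\bt(\alpha))/\W_p^-(1)$ is $|\alpha|_K^{3/2}$ times a character of the dual group. This character has highest weight $(a,0,0,-b)$ for $\GL_4$ if $p$ splits, and $(a,0)$ for $\mathrm{SO}_5$ if $p$ is inert, where $a,b\geq0$ are the valuations of $\alpha$. The generating series of these characters are
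\[
\frac{1-XY}{\prod_{i=1}^4(1-z_iX)(1-z_i^{-1}Y)}\qquad\text{and}\qquad\frac{1+X}{\prod_{i=1}^2(1-z_iX)(1-z_i^{-1}X)} .
\]
In both cases the numerator cancels $f_p(1)$. Thus, for $p\notin S$, \eqref{local} gives
\[
Z_p=\frac{L_p(s+s_1+\frac12,\pi_K\otimes\chi)\,L_p(u,\pi_K\otimes\chi^{-1})}{L_p(2s+1,\pi_K,\mathrm{As})} .
\]

\emph{Step 5: the primes in $S$.} Right translation by $\bu'(x)$ multiplies $\W_p^-(\bt(\alpha))$ by $\psi(\pm(\alpha x,1))$. Choose $\varrho_p$ to be the integral combination of the $\bu'(x)$ which multiplies it by the characteristic function of a small open subgroup of $(K\otimes\Q_p)^\times$. Next let $\varphi_K$ be the characteristic function of a sufficiently small lattice. Finally let $f_p$ come from the characteristic function of a sufficiently small neighborhood of $(0,1)$. Then $Z_p^-$ is a unit, independent of $s$, times the value $\W_p^-(1)$ for the original section $\Phi_s$. At $s_0$ this value is a unit for $p\in\Sigma$, by Lemma \ref{data}. If $3\notin\Sigma$, then at $p=3$ it is $L_3(w,\pi_K,\mathrm{As})^{-1}$.

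\emph{Step 6: conclusion.} The global functional equation gives
\[
L^S(u,\pi_K\otimes\chi^{-1})\prod_{p\in S}\gamma_p^{-1}=\gamma_\infty\,L^S(1-u,\pi_K\otimes\chi).
\]
At $s=s_0$ we have $\gamma_\infty=\pm\Gamma_\C(j)^2/\Gamma_\C(w)^2\doteq\pi^{2w-2j}$. The points $s_0+s_1+\frac12$ and $1-u$ correspond to the classical points $k-1$ and $j$. Moreover
\[
L^\Sigma(w,\pi_K,\mathrm{As})=L^\Sigma(\Sym^2\phi,m)\,L^\Sigma(\chi_K^w,w).
\]
Together with \eqref{arch} this proves the theorem.
\end{proof}

\section{Congruence}\label{cong}

\subsection{The Eisenstein ideal}
The representations $\Pi$ contributing to $\mS$ are cuspidal and cohomological. So their Hecke eigenvalues are integral, and we may assume that they lie in $\Oo$. Let $\T\subset\prod_\Pi\Oo$ be the image of $\mH$. The \emph{Eisenstein ideal} $I\subset\T$ is the image of $\ker\lambda_\phi$.

\begin{thm}\label{main}
Let $\phi\in S_k(N,\chi_K^k)$ be a newform with $k\geq4$, and let $\ell$ satisfy \eqref{hyp}. Let $m$ be even with $k<m\leq2k-2$, let $w=m-k+1$, and let $\Sigma$ be as in Section \ref{mf}. Then for a suitable level $\mK$, hyperspecial outside $\Sigma$,
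\[
\length_\Oo\T/I\ \geq\ \val_\varpi\Lint_\Sigma(\Sym^2\phi,m)+\val_\varpi\Lint_\Sigma(\chi_K^w,w).
\]
\end{thm}

\begin{proof}
Choose $\Xi$ and $\mK$ by Lemma \ref{data}. Then choose $\chi$ by Proposition \ref{unit}, with conductor large enough for Proposition \ref{period}. Theorem \ref{formula} provides a test datum with
\[
\mP(\mE)\doteq\frac{\Omega}{\Lint_\Sigma(\Sym^2\phi,m)\,\Lint_\Sigma(\chi_K^w,w)} .
\]
Let $T\in\mH$ annihilate $\mS$. By Lemma \ref{L2}, the form $T(\Xi-\mE)$ is closed and is a smooth vector in $L^2$. Its projection to $\mS$ is zero. By Propositions \ref{period}(ii) and \ref{integral},
\[
\lambda_\phi(T)\,\mP(\mE)=\mP(T\Xi)\in\Omega\Zl .
\]
So $\lambda_\phi(T)$ is divisible by the product of the two $L$-values. As $\T/I$ is the quotient of $\Oo$ by all such $\lambda_\phi(T)$, the theorem follows.
\end{proof}

\subsection{The unitary analogue of Harder's conjecture}

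\begin{cor}\label{harder}
Let $\phi$, $\ell$ and $m$ be as in Theorem \ref{main}, with $m>k+1$. Suppose that $\varpi$ divides $L(\Sym^2\phi,m)/\pi^{2m-k+1}\Omega$. Then there is a cuspidal automorphic representation $\Pi$ of $\U(2,2)$ with the following properties.
\begin{enumerate}
\item[(i)] $\Pi$ is unramified at all primes not dividing $ND$.
\item[(ii)] $\Pi_\infty$ is a discrete series representation with the infinitesimal character of $\Pi(\phi)=\Ind(\pi_K|\det|_K^{(m-k)/2})$, and $\Pi$ contributes to cuspidal cohomology in degree $4$.
\item[(iii)] $\lambda_\Pi(T)\equiv\lambda_\phi(T)\pmod\varpi$ for all Hecke operators $T$ away from $ND\ell$.
\end{enumerate}
\end{cor}

\begin{proof}
Let $\Sigma$ consist of the primes dividing $ND$. Omitting Euler factors multiplies the $L$-value by an integral number, so $\T/I\neq0$. Take $\Pi$ corresponding to a minimal prime below a maximal ideal containing $I$, and use Lemma \ref{cusp}.
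\end{proof}

For odd $k$ and $N=D$ these are the congruences predicted by Dummigan, at all the critical points covered by his conjecture. In the notation of \cite[\S8.4]{Kl15} the weight is called $k-1$, and our $m$ is $2k-4-2j$.

\section{The Bloch--Kato conjecture}\label{bk}

\subsection{Selmer groups}
Let $W$ be the quotient of an $\ell$-adic representation of $G_\Q$ by a stable lattice. Let $H^1_\Sigma(\Q,W)$ be the group of classes which are unramified outside $\Sigma\cup\{\ell\}$ and lie in the Bloch--Kato subgroup $H^1_f(\Q_\ell,W)$. Put
\[
W_m=\Sym^2\rho_\phi(1-m)\otimes E/\Oo=\ad^0\rho_\phi\otimes\chi_K^k\epsilon^{1-w}\otimes E/\Oo .
\]
The Bloch--Kato conjecture predicts equality in the following theorem.

\begin{thm}\label{selmer}
Let $\phi$ be a newform of weight $k\geq4$ and level $N$, and let $\ell>2k$ be a prime not dividing $N$. Assume one of the following.
\begin{enumerate}
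\item[(a)] $\phi$ has trivial character and $\ov\rho_\phi$ is absolutely irreducible.
\item[(b)] $\phi$ has character $\chi_K$ and $\ov\rho_\phi|_{G_K}$ is absolutely irreducible.
\end{enumerate}
Let $\Sigma$ be a finite set of primes containing the divisors of $N$ but not $\ell$. Then for every even $m$ with $k<m\leq2k-2$,
\[
\length_\Oo H^1_\Sigma(\Q,W_m)\ \geq\ \val_\varpi\Lint_\Sigma(\Sym^2\phi,m).
\]
\end{thm}

We begin with some reductions. In case (a), $\ov\rho_\phi$ is induced from at most three quadratic fields, so we can choose $K$ satisfying \eqref{hyp}. Adding a prime $p$ to $\Sigma$ increases the left side by at most the length of $H^1(I_p,W_m)^{\mathrm{Frob}_p}=W_m(-1)^{\mathrm{Frob}_p}$. This length is the valuation of the Euler factor, by which the right side increases. So we may enlarge $\Sigma$, and we take it as in Section \ref{mf}.

Put $W'=(E/\Oo)(\chi_K^w\epsilon^{1-w})$. Since $w\geq2$, we have $H^1_f(\Q_\ell,W')=0$. By the main conjecture \cite{MazW}, the classes in $H^1(\Q,W')$ which are unramified away from $\ell$ and trivial at $\ell$ form a module of length at most $\val_\varpi L(\chi_K^w,1-w)$. The same count of Euler factors gives
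\begin{equation}\label{mw}
\length_\Oo H^1_\Sigma(\Q,W')\leq\val_\varpi\Lint_\Sigma(\chi_K^w,w).
\end{equation}

Let $n_0$ be the right side in Theorem \ref{main}. If $n_0\leq0$ there is nothing to prove. Otherwise we replace $I$ by $I+\varpi^{n_0}\T$ and localize $\T$ at the maximal ideal containing $I$. Then $\T/I=\Oo/\varpi^{n_0}$.

\subsection{Galois representations}
Let $c$ denote complex conjugation. We use the following results. Each $\Pi$ belonging to $\T$ has a parameter $\boxplus\,\tau_i[d_i]$ with conjugate self-dual cuspidal $\tau_i$ \cite{Mok}. The Galois representations of the $\tau_i$ \cite{Shin,CH} give, after a Tate twist, a four-dimensional representation $r_\Pi$ of $G_K$. It is unramified outside $\Sigma\cup\{\ell\}$, where it matches the Satake parameters. It is crystalline above $\ell$, with weights $0,w-1,k-1,m-1$. The summand $r$ attached to each $\tau_i[d_i]$ satisfies $r^c\cong r^\vee\otimes\epsilon^{m-1}$. If the parameter is cuspidal, then $r_\Pi$ is pure \cite{Car}. If moreover $r_\Pi$ is irreducible, there is a non-degenerate \emph{symmetric} form with
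\begin{equation}\label{sign}
\langle r_\Pi(g)x,\,r_\Pi(cgc)y\rangle=\epsilon(g)^{m-1}\langle x,y\rangle ;
\end{equation}
see \cite[Theorem 1.2]{BC11}.

Put $\rho_1=\rho_\phi|_{G_K}$ and $\rho_2=\rho_1\otimes\epsilon^{w-1}$. The trace of $r=\prod r_\Pi$ takes values in $\T$, and it is congruent to $\tr\rho_1+\tr\rho_2$ modulo $I$. All the weights lie in the Fontaine--Laffaille range \cite{FL}. In particular $\ov\rho_1\not\cong\ov\rho_2$.

\begin{lemma}\label{irred}
Each $\Pi$ belonging to $\T$ has a cuspidal parameter, and $r_\Pi$ is irreducible.
\end{lemma}

\begin{proof}
The duality interchanges the irreducible representations $\ov\rho_1$ and $\ov\rho_2$. So the parameter has a single summand $\tau[d]$, and $d\leq2$. If $d=2$, then $\Pi_\infty$ lies in an Adams--Johnson packet \cite{AMR} whose Levi subgroups are $\U(2)\times\U(2)$ and $\U(1,1)\times\U(1,1)$. Its cohomology then has type $(4,0)$, $(0,4)$ or $(p,p)$, contrary to Lemma \ref{cusp}. Hence $d=1$.

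If $r_\Pi$ were reducible, it would have a constituent lifting $\ov\rho_1$. By Fontaine--Laffaille theory this constituent has weights $0$ and $k-1$ at every embedding. Its determinant is then $\epsilon^{k-1}$ times a finite character. Since $m\neq k$, this contradicts purity.
\end{proof}

\subsection{Construction of Selmer classes}
We follow the lattice method of \cite{Urban,BC09}. The use of the sign \eqref{sign} is due to Berger \cite{Berger}.

\begin{proof}[Proof of Theorem \ref{selmer}]
Let $R$ be the image of $\T[G_K]$ in $M_4(\T\otimes E)$. It is stable under the adjoint for \eqref{sign}. By \cite[\S\S1.4, 1.8]{BC09} there are mutually adjoint idempotents $\varepsilon_1,\varepsilon_2\in R$ with sum $1$ which lift those of $\ov\rho_1,\ov\rho_2$, and
\[
R=\begin{bmatrix}M_2(\T)&M_2(B)\\M_2(B')&M_2(\T)\end{bmatrix},\qquad r(g)=\begin{bmatrix}a(g)&b(g)\\ *&d(g)\end{bmatrix}.
\]
Here $B$ and $B'$ are finitely generated $\T$-submodules of $\T\otimes E$. By \cite[Proposition 1.5.1]{BC09} we have $BB'\subset I$, and we may assume that $a\equiv\rho_1$ modulo $I$. The images of $\varepsilon_1$ and $\varepsilon_2$ are isotropic. Put $C=\rho_\phi(c)$, and choose the basis of the second image so that its pairing with the first is $\langle x,y\rangle=\det(x,Cy)$. Then \eqref{sign} gives $d\equiv\rho_2$ modulo $I$.

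By Lemma \ref{irred}, $B$ is a faithful $\T$-module. Its Fitting ideal is therefore zero, and
\begin{equation}\label{fitt}
\length_\Oo B/IB\geq n_0 .
\end{equation}
For $f\in\Hom_\Oo(B/IB,E/\Oo)$ the function $z(g)=f(b(g))\rho_2(g)^{-1}$ is a cocycle with values in $\Hom(\rho_2,\rho_1)\otimes E/\Oo$. The map $f\mapsto[z]$ is injective. Indeed, if $z$ is a coboundary, there is a matrix $X$ with $f(b(x))=a(x)X-Xd(x)$ for all $x\in R$. Taking $x\in\varepsilon_1R\varepsilon_2$ gives $f=0$.

The class $[z]$ is unramified outside $\Sigma\cup\{\ell\}$. The extension which it defines is an $R$-module of finite length. So it is a subquotient of a lattice in a sum of the $r_\Pi$, and it comes from a Fontaine--Laffaille module at each place above $\ell$. An extension of Fontaine--Laffaille modules between reductions of free ones lifts to characteristic zero. Hence $[z]$ lies in $H^1_f$ at these places (cf.\ \cite[\S2.1]{DFG}).

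Now apply \eqref{sign} to two vectors in the image of $\varepsilon_2$. We get
\[
\det(z(g)y_1,Cy_2)+\det(z(cgc)y_2,Cy_1)=0\qquad\text{for all }y_1,y_2 .
\]
Since $\det C=-1$, this says that $Cz(cgc)C$ is minus the adjugate of $z(g)$. So the trace-zero part $z_0$ of $z$ satisfies $Cz_0(cgc)C=z_0(g)$, and the scalar part $z'$ satisfies $z'(cgc)=-z'(g)$. On the other hand
\[
(\chi_K^k\epsilon^{1-w})(c)=1,\qquad(\chi_K^w\epsilon^{1-w})(c)=-1 .
\]
As $\ell$ is odd, $z_0$ and $z'$ descend uniquely to classes in $H^1(\Q,W_m)$ and $H^1(\Q,W')$. The descent is half the corestriction, so it preserves the local conditions. We obtain an injection
\[
\Hom_\Oo(B/IB,E/\Oo)\hookrightarrow H^1_\Sigma(\Q,W_m)\oplus H^1_\Sigma(\Q,W').
\]
The theorem follows from \eqref{fitt} and \eqref{mw}.
\end{proof}

\begin{cor}\label{primitive}
Let $\phi\in S_k(D,\chi_K)$ be a newform with $k\geq5$, and let $\ell$ satisfy \eqref{hyp}. For every even $m$ with $k<m\leq2k-2$, the Bloch--Kato Selmer group satisfies
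\[
\length_\Oo H^1_f(\Q,W_m)\ \geq\ \val_\varpi\frac{L(\Sym^2\phi,m)}{\pi^{2m-k+1}\,\Omega^+\Omega^-}.
\]
\end{cor}

\begin{proof}
For $p\mid D$ the inertia group acts on $\rho_\phi$ through a group of order $2$. So $W_m^{I_p}$ is divisible, and $H^1_f(\Q_p,W_m)$ is the group of unramified classes. Imposing this condition lowers the length by at most that of $W_m^{I_p}(-1)^{\mathrm{Frob}_p}$, which is the valuation of the Euler factor at $p$.
\end{proof}

For $m=k+1$ the module is $\ad^0\rho_\phi(-1)\chi_K\otimes E/\Oo$. In this case Corollary \ref{primitive} is one of the two inclusions in the conjecture stated at the end of \cite{Kl15}.

\end{document}
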